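\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,array}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sY}{\mathscr Y}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bq}{\mathbf q}
\newcommand{\bt}{\mathbf t}
\newcommand{\by}{\mathbf y}
\newcommand{\eps}{\varepsilon}
\newcommand{\rsum}{\sideset{}{^*}\sum}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Prime gaps under the Elliott--Halberstam conjecture]{Prime gaps of size at most six under the Elliott--Halberstam conjecture}
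\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Elliott--Halberstam conjecture implies $\liminf (p_{n+1}-p_n)\le 6$. The best previous bound under this hypothesis was Maynard's $12$. Polymath reached $6$, the limit set by the parity obstruction, under a generalized form of the conjecture, and left open whether the original form suffices.

More generally, take admissible linear forms and any graph on them which is not bipartite. Under the Elliott--Halberstam conjecture we show that the two ends of some edge are simultaneously prime infinitely often. These are exactly the graphs to which the parity obstruction does not apply. The proof uses a version of Bombieri's asymptotic sieve with a strong error term, and needs no numerical computation.
\end{abstract}

\keywords{Gaps between primes, asymptotic sieve, parity problem}
\subjclass[2020]{Primary 11N05, 11N35; Secondary 11P32}

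\maketitle

\section{Introduction}\label{sec:intro}

Sieve methods produce small gaps between primes from information about primes in arithmetic progressions. Write $p_n$ for the $n$th prime, and let
\[
H_1:=\liminf_{n\to\infty}\,(p_{n+1}-p_n),\qquad
E(y;m):=\max_{(a,m)=1}\Big|\pi(y;m,a)-\frac{\pi(y)}{\phi(m)}\Big|.
\]
The conjecture of Elliott and Halberstam \cite{EH} states that for every fixed $\vartheta<1$ and $A>0$,
\begin{equation}\label{EH}
\sum_{m\le y^{\vartheta}}E(y;m)\ll_{\vartheta,A}\frac{y}{(\log y)^A}.\tag{EH}
\end{equation}
For $\vartheta<1/2$ this is the Bombieri--Vinogradov theorem.

Goldston, Pintz and Y\i ld\i r\i m \cite{GPY} showed that \eqref{EH} implies $H_1\le16$, and Maynard \cite{Maynard} improved this to $H_1\le12$. Polymath \cite{Polymath} obtained $H_1\le6$ from the \emph{generalized} Elliott--Halberstam conjecture (GEH), which asks for the analog of \eqref{EH} for general Dirichlet convolutions. They also adapted Selberg's parity argument to explain why purely sieve-theoretic methods should not go below $6$. This left a gap between $6$ and $12$. In the introduction to \cite{Polymath} the authors report that they could not improve on $12$ with \eqref{EH} alone, and they raise the possibility that \eqref{EH} is enough to reach $6$.

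The aim of this paper is to show that it is. The works above construct a Selberg sieve weight under which a tuple contains more than one prime on average. We instead study what the \emph{absence} of prime pairs would imply. By Bombieri's asymptotic sieve \cite{Bombieri}, it would fix the parity of the number of prime factors of the almost primes near a prime. We show that the resulting parity conditions are inconsistent.

\subsection{Results from the literature}
Table \ref{table} lists the principal bounds for $H_1$. Further unconditional improvements have been announced recently; see the introduction of \cite{Lewulis} for references.

\begin{table}[ht]
\setlength{\extrarowheight}{3pt}
\begin{tabular}{|c|r|l|}
\hline
Hypothesis & Bound for $H_1$ & Reference\\
\hline
none & $70\,000\,000$ & Zhang \cite{Zhang}\\
none & $600$ & Maynard \cite{Maynard}\\
none & $246$ & Polymath \cite{Polymath}\\
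none & $240$ & Stadlmann \cite{Stadlmann}\\
EH & $16$ & Goldston--Pintz--Y\i ld\i r\i m \cite{GPY}\\
EH & $12$ & Maynard \cite{Maynard}\\
GEH & $6$ & Polymath \cite{Polymath}\\
\hline
\end{tabular}
\medskip
\caption{Earlier bounds for $H_1$}\label{table}
\end{table}

Our method is closer to a different line of work. Bombieri \cite{Bombieri} showed that the almost primes in a sequence with level of distribution $x^{1-o(1)}$ are governed by a single parameter, the density of primes in the sequence; see also Friedlander and Iwaniec \cite{FI78}. Ford \cite{Ford} showed that no fixed level $x^{1-\eta}$ gives Bombieri's asymptotic formulas exactly. The asymptotic sieve and \eqref{EH} imply that $p-2$ is infinitely often either a prime or a product of two primes, one of them less than $p^{\eps}$; see Debouzy \cite{Debouzy}. Such unbalanced products are central to our argument.

Recently Lau \cite{Lau} deduced from \eqref{EH} that every non-negative real number is a limit point of $(p_{n+1}-p_n)/\log p_n$. That proof also reaches a contradiction by carrying a parity condition on almost primes around a cycle of odd length. The members of the cycle there are intervals of length $\asymp\log x$, over which the shifts are summed. Here they are individual linear forms.

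\section{Main Results}\label{sec:results}

\subsection{Gaps of size at most six}
Let $L_j(n)=a_jn+b_j$ $(1\le j\le k)$ be linear forms with integer coefficients. Let $\rho(p)$ be the number of roots of $L_1\cdots L_k$ modulo $p$, and put
\[
\Delta:=\prod_{j}a_j\prod_{i<j}(a_ib_j-a_jb_i),\qquad
\fS:=\prod_p\Big(1-\frac{\rho(p)}p\Big)\Big(1-\frac1p\Big)^{-k}.
\]
The forms are \emph{admissible} if $\Delta\ne0$ and $\rho(p)<p$ for every prime $p$.

\begin{thm}[Two primes in every admissible triple]\label{thm:six}
Assume \eqref{EH}. If $n+h_1$, $n+h_2$, $n+h_3$ are admissible, then at least two of them are prime for infinitely many $n$. In particular,
\[
\liminf_{n\to\infty}\,(p_{n+1}-p_n)\le6.
\]
\end{thm}

The last assertion is the case $(h_1,h_2,h_3)=(0,2,6)$. Our proof uses \eqref{EH} for $\vartheta$ arbitrarily close to $1$. Unlike the arguments of \cite{GPY,Maynard}, it does not come with a numerical value of $\vartheta$ that suffices.

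\subsection{Prime pairs along the edges of a graph}
Theorem \ref{thm:six} is the case of a triangle in the following result. We write $P^-(n)$ for the least prime factor of $n$, with $P^-(1)=\infty$, and $[k]=\{1,\dots,k\}$.

\begin{thm}[Non-bipartite graphs]\label{thm:graph}
Assume \eqref{EH}. Let $k\ge3$ and $K\ge1$, and let $G$ be a simple graph on $[k]$ which is not bipartite. There are $c>0$ and $x_0$ such that the following holds. If $x\ge x_0$ and $L_1,\dots,L_k$ are admissible forms with
\begin{equation}\label{eq:size}
x/K\le L_j(u)\le Kx\qquad(x\le u\le2x,\ j\in[k]),
\end{equation}
then there are at least $c\,\fS x/(\log x)^k$ integers $n\in(x,2x]$ for which
\begin{itemize}
\item[(i)] $L_i(n)$ and $L_j(n)$ are both prime for some edge $\{i,j\}$ of $G$, and
\item[(ii)] $P^-(L_1(n)\cdots L_k(n))\ge x^c$.
\end{itemize}
\end{thm}

The condition on $G$ is the one suggested by the parity obstruction, in the general form described by Tao \cite{Tao}. Let $\lambda$ be the Liouville function. When $G$ is bipartite, one can restrict to those $n$ for which $\lambda(L_j(n))$ takes one sign on one side of $G$ and the other sign on the other side. Then no edge is a pair of primes, and standard conjectures on $\lambda$ predict that the sieve does not notice the restriction. Theorem \ref{thm:graph} covers every graph that this heuristic does not exclude. It will be proven in Section \ref{sec:parity}.

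\subsection{Two disjunctions}
The constant terms $b_j$ in Theorem \ref{thm:graph} may have size $x$, so the theorem applies to problems of Goldbach type. Our first corollary was proven under GEH in \cite{Polymath}.

\begin{cor}\label{cor:goldbach}
Assume \eqref{EH}. Then at least one of the following holds.
\begin{itemize}
\item[(a)] There are infinitely many twin primes.
\item[(b)] For every sufficiently large multiple $N$ of $6$, each of the sets $\{N-2,N\}$ and $\{N,N+2\}$ contains a sum of two primes.
\end{itemize}
\end{cor}

The second comes from a cycle of length five.

\begin{cor}\label{cor:pentagon}
Assume \eqref{EH}. Then at least one of the following holds.
\begin{itemize}
\item[(a)] For every positive multiple $h$ of $6$, there are infinitely many primes $p$ with $p+h$ prime.
\item[(b)] There are infinitely many primes $p$ with $2p+1$ prime, and every sufficiently large odd integer has the form $2p+p'$ with $p,p'$ prime.
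\end{itemize}
\end{cor}

Both corollaries will be proven in Section \ref{sec:corollaries}.

\section{Outline}\label{sec:outline}

This section is an informal account of the argument for $n$, $n+2$, $n+6$. All three numbers are restricted to have no very small prime factors.

Consider a non-negative sequence with level of distribution $x^{1-o(1)}$ which contains $\sigma$ times the expected number of primes. Bombieri's theorem says that it contains $\sigma$ times the expected number of products of $h$ primes when $h$ is odd, and $2-\sigma$ times the expected number when $h$ is even. We only use the two extreme cases. On the almost primes of the sequence,
\begin{equation}\label{eq:extremes}
\sigma=0\iff\lambda=+1\text{ almost always},\qquad
\sigma=2\iff\lambda=-1\text{ almost always}.
\end{equation}
Under \eqref{EH} this applies to one linear form when another is required to be prime.

Suppose that no two of $n,n+2,n+6$ are ever prime together. By \eqref{eq:extremes},
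\begin{align}
n\text{ prime}&\implies\lambda(n+2)=+1,\label{eq:out1}\\
n\text{ or }n+2\text{ prime}&\implies\lambda(n+6)=+1.\label{eq:out2}
\end{align}
These statements are consistent with one another. To go further, we restrict to $n+6=qm$, where $q$ is a prime of size about $x^\delta$ and $\delta\to0$ slowly. Removing $q$ reverses the parity, so the conclusion of \eqref{eq:out2} becomes $\lambda(m)=-1$. By the second half of \eqref{eq:extremes}, each of $(n,m)$ and $(n+2,m)$ is a pair of primes twice as often as expected.

The number of prime pairs is symmetric in the two members of the pair. Moreover, since $q=x^{o(1)}$, the hypothesis \eqref{EH} for the primes $m$ still gives level $x^{1-o(1)}$. We may therefore apply \eqref{eq:extremes} to the pair $(n+2,m)$ in the other direction, and obtain
\begin{equation}\label{eq:out3}
m\text{ prime}\implies\lambda(n+2)=-1.
\end{equation}
Now \eqref{eq:out1} and \eqref{eq:out3} show that $n$ and $m$ are almost never both prime, which is a contradiction. For a longer odd cycle we remove a small prime from every second form.

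The usual form of Bombieri's theorem is not accurate enough to justify these steps. When we study two of $k$ forms, the other $k-2$ must be sifted by the primes below some $x^\beta$. This lowers the level of distribution to roughly $x^{1-\beta}$, so \eqref{eq:extremes} only becomes exact as $\beta\to0$. But its conclusion concerns numbers whose prime factors exceed a fixed power $x^\alpha$, and to combine the conclusions for different pairs we need all $k$ forms to have this property. Imposing it on the other forms selects a proportion of about $(\beta/\alpha)^{k-2}$ of the sequence. The error in \eqref{eq:extremes} must therefore be $o(\beta^{k-2})$. The classical argument with $\Lambda_2$, where $\Lambda_j=\mu*\log^j$, gives an error of about $\beta$, which fails already for $k=3$.

We obtain an error smaller than any power of $\beta$. The sieve evaluates $\Lambda_{j_1}*\cdots*\Lambda_{j_s}$ with an error of about $\beta^{j_1+\cdots+j_s-s}$, so we look for identities in which each term has few factors. The first useful one is
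\[
6(\Lambda\log)*(\Lambda\log)+\Lambda\log^3=3\Lambda_2*\Lambda_2-4\Lambda_1*\Lambda_3+\Lambda_4,
\]
which relates primes to products of two primes with an error of about $\beta^2$. Newton's formulas for symmetric polynomials give such identities to every order.

\subsection{Schematic of the paper}
Section \ref{sec:setup} defines the sets of vectors that we sift, and reduces Theorem \ref{thm:graph} to a statement about them.

Section \ref{sec:tools} contains the convolution identities and some standard estimates.

Section \ref{sec:sieve} establishes the asymptotic sieve with a strong error term. Its main result, Theorem \ref{thm:sieve}, is unconditional.

Section \ref{sec:distribution} verifies the hypotheses of that sieve from \eqref{EH}. It is independent of Section \ref{sec:sieve}.

Section \ref{sec:parity} combines the two to prove Theorem \ref{thm:graph}, and Section \ref{sec:corollaries} deduces the corollaries.

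\section{Technical setup and reductions}\label{sec:setup}

\subsection{Rough numbers}
The parameter $x$ tends to infinity along a sequence, and any object not described as fixed may depend on $x$. The numbers $k$, $K$ and $\beta$ are always fixed. Every estimate is asserted for $x$ sufficiently large in terms of the fixed quantities, and $o(1)$ refers to $x\to\infty$. Implied constants may depend on $k$ and $K$, but \emph{they depend on $\beta$ only when this is shown by a subscript}. In particular, a term $o(1)$ can be absorbed into $O(\beta^A)$ for any fixed $A$.

We call $n$ \emph{$\beta$-rough} if $P^-(n)\ge x^\beta$, and we write $\sum^*$ for a sum over $\beta$-rough integers. With $\gamma$ denoting Euler's constant, put
\begin{equation}\label{eq:params}
z=x^\beta,\qquad V=\frac{e^{-\gamma}}\beta,\qquad \eta=\beta\log^2\frac1\beta,\qquad \eps=\exp\Big(-\frac12\log^2\frac1\beta\Big).
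\end{equation}
When using these quantities we take $\beta$ small enough that $V\ge1$ and $\beta\le\eta\le1/4$. Note that $\eta\to0$ as $\beta\to0$, and that $\eps\ll_A\beta^A$ for every $A$.

\subsection{Systems}

\begin{defn}[Systems]\label{def:system}
A \emph{system} consists of a finite multiset $\sY$ of vectors $\by=(y_1,\dots,y_k)\in\NN^k$ and a number $X=x^{1+o(1)}$. We require that $y_j=x^{1+o(1)}$ uniformly for $\by\in\sY$ and $j\in[k]$, and that no integer occurs more than $x^{o(1)}$ times as a $j$th coordinate. For a property $\cP$ of vectors, we write
\[
N_\beta(\cP):=\frac1X\,\#\{\by\in\sY:\ y_1,\dots,y_k\text{ are }\beta\text{-rough and }\cP\text{ holds}\}.
\]
\end{defn}

\begin{defn}[Well-distributed systems]\label{def:wd}
A system is \emph{well-distributed} if, for all $i\ne j$, all fixed $A\ge1$ and all sufficiently small $\beta>0$,
\begin{equation}\label{eq:WD}
\rsum_{d\le x^{1-\eta}}\tau(d)^A\,\Big|N_\beta(y_i\text{ prime},\ d\mid y_j)-\frac{V^{k-1}}d\Big|\ll_A\beta^A.
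\end{equation}
\end{defn}

In a well-distributed system the expected value of $N_\beta(y_i,y_j\text{ prime})$ is $V^{k-2}$. The next definition describes the two extreme cases in \eqref{eq:extremes}. Both notions are symmetric in $i$ and $j$.

\begin{defn}[Empty and saturated pairs]\label{def:pairs}
A pair $\{i,j\}$ of distinct indices is \emph{empty} if
\[
N_\beta(y_i,y_j\text{ prime})=o(1)
\]
for every fixed $\beta>0$. It is \emph{saturated} if
\[
N_\beta(y_i,y_j\text{ prime})=\big(2+O_A(\beta^A)\big)V^{k-2}
\]
for every fixed $A\ge1$ and every $\beta>0$ which is sufficiently small in terms of $A$.
\end{defn}

Taking $A=1$ and $\beta$ small shows that no pair is both empty and saturated.

\subsection{The systems attached to linear forms}
Let $L_1,\dots,L_k$ be admissible forms satisfying \eqref{eq:size}. They may depend on $x$. Then $|a_j|\le K$ and $b_j\ll x$, so $|\Delta|\le x^{O(1)}$. Admissibility implies $(a_j,b_j)=1$, and hence $\rho(p)\le\min(k,p-1)$. If $p\nmid\Delta$, then each form has one root modulo $p$ and these roots are distinct, so $\rho(p)=k$. It follows that
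\begin{equation}\label{eq:sing}
1\ll\fS\ll\big(|\Delta|/\phi(|\Delta|)\big)^k=x^{o(1)}.
\end{equation}

Let $S\subseteq[k]$ be fixed, and let $\delta=\delta(x)$ satisfy
\begin{equation}\label{eq:delta}
\delta=o(1),\qquad\delta\ge(\log x)^{-1/2}.
\end{equation}
For $j\in S$ let $\cQ_j$ be the set of primes in $(x^{j\delta},x^{(j+1)\delta}]$ which do not divide $\Delta$. For $j\notin S$ let $\cQ_j=\{1\}$. Since $\Delta$ has $O(\log x)$ prime factors, Mertens' theorem gives
\[
H:=\prod_{j=1}^k\sum_{q\in\cQ_j}\frac1q\asymp1.
\]

\begin{defn}[The systems $\sY(S,\delta)$]\label{def:YS}
The system $\sY(S,\delta)$ contains one vector
\[
\by=\big(L_1(n)/q_1,\dots,L_k(n)/q_k\big)
\]
for each integer $n\in(x,2x]$ and each $\bq\in\cQ_1\times\cdots\times\cQ_k$ such that $q_j\mid L_j(n)$ for all $j$. Its normalizing factor is $X=H\fS x/(\log x)^k$.
\end{defn}

There are $x^{o(1)}$ choices for $\bq$, and $n$ is determined by $\bq$ and any one $y_j$. So the requirements of Definition \ref{def:system} are met. When $S=\emptyset$ the system does not involve $\delta$, and we call it $\sY_0$.

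\subsection{Reduction of Theorem \ref{thm:graph}}

\begin{prop}\label{prop:cycle}
Assume \eqref{EH}, and let $t$ be a fixed odd integer with $3\le t\le k$. Then the pairs $\{1,2\},\{2,3\},\dots,\{t-1,t\},\{t,1\}$ are not all empty in $\sY_0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:graph} assuming Proposition \ref{prop:cycle}]
The graph $G$ contains an odd cycle, which we may label $1,2,\dots,t$. Suppose that the theorem fails. Then there is a sequence $x\to\infty$, with a choice of forms for each $x$, along which the conclusion is false for some $c=c(x)\to0$. For any fixed $\beta>0$ we eventually have $c\le\beta$. Then $N_\beta(y_i,y_j\text{ prime})<c$ in $\sY_0$ for each edge $\{i,j\}$ of $G$. Thus every edge is empty, contrary to Proposition \ref{prop:cycle}.
\end{proof}

\section{Notation and basic tools}\label{sec:tools}

\subsection{Notational conventions}
\begin{itemize}
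\item The letter $p$ is reserved for primes.
\item $\mu$, $\Lambda$, $\phi$ and $\tau$ are the M\"obius, von Mangoldt, Euler and divisor functions.
\item $\Omega(n)$ counts the prime factors of $n$ with multiplicity, so $\lambda(n)=(-1)^{\Omega(n)}$.
\item $f*g$ is the Dirichlet convolution, and $f^{*h}$ is the $h$-fold convolution of $f$. Products and powers written without a star are pointwise.
\end{itemize}

\begin{defn}[Normalized von Mangoldt functions]
For integers $j\ge0$ and $a\ge1$, put
\[
T(n):=\frac{\log n}{\log x},\qquad M_j:=\mu*T^j,\qquad U_a(n):=\frac{\Lambda(n)}{\log x}\cdot\frac{T(n)^{a-1}}{(a-1)!}.
\]
\end{defn}

Thus $M_j=\Lambda_j/(\log x)^j$, and $M_0$ is the identity for convolution. The function $U_a$ is non-negative, and $U_a(p)=T(p)^a/(a-1)!$.

\subsection{Combinatorial identities}

\begin{lem}[Identities with few factors]\label{lem:identity}
Let $h,r\ge1$ be integers. Then $U_r^{*h}+(-1)^hU_{hr}$ is a linear combination, with rational coefficients depending only on $h$ and $r$, of functions $M_{j_1}*\cdots*M_{j_s}$ with
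\[
j_1,\dots,j_s\ge1,\qquad j_1+\cdots+j_s=hr,\qquad s\le hr-r.
\]
\end{lem}

\begin{proof}
Pointwise multiplication by $T$ is a derivation of the ring of arithmetic functions under convolution. Applying it $j-1$ times to $T=U_1*1$ gives
\[
\frac{T^j}{(j-1)!}=\sum_{a=1}^jU_a*\frac{T^{j-a}}{(j-a)!}.
\]
Convolving with $\mu$, we obtain
\begin{equation}\label{eq:newton1}
j\cdot\frac{M_j}{j!}=\sum_{a=1}^jU_a*\frac{M_{j-a}}{(j-a)!}\qquad(j\ge1).
\end{equation}

Let $J=hr$. In variables $u_1,\dots,u_J$, let $\sigma_0=1,\sigma_1,\dots,\sigma_J$ be the elementary symmetric polynomials and let $P_a=u_1^a+\cdots+u_J^a$. Newton's formulas state that
\begin{equation}\label{eq:newton2}
j\sigma_j=\sum_{a=1}^j(-1)^{a-1}P_a\sigma_{j-a}\qquad(1\le j\le J).
\end{equation}
The symmetric polynomials over $\QQ$ are freely generated by $\sigma_1,\dots,\sigma_J$. Hence there is a homomorphism of $\QQ$-algebras from them to the arithmetic functions which sends $\sigma_j$ to $M_j/j!$. By \eqref{eq:newton1}, \eqref{eq:newton2} and induction, it sends $P_a$ to $(-1)^{a-1}U_a$ for $a\le J$. It therefore sends
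\[
P_r^h-P_{hr}\quad\text{to}\quad(-1)^{(r-1)h}\big(U_r^{*h}+(-1)^hU_{hr}\big).
\]

The polynomial $P_r^h-P_{hr}$ is homogeneous of degree $J$, so it is a linear combination of distinct products $\sigma_{j_1}\cdots\sigma_{j_s}$ with $j_i\ge1$ and $j_1+\cdots+j_s=J$. In lexicographic order these products have distinct leading monomials, and the leading monomial of a product of $s$ factors has degree $s$ in $u_1$. The greatest of the leading monomials that occur cannot cancel. So every $s$ that occurs is at most the degree of $P_r^h-P_{hr}$ in $u_1$. That degree is at most $hr-r$, because the terms $u_1^{hr}$ cancel.
\end{proof}

\subsection{Sieve estimates}
A $\beta$-rough integer $n\le x^2$ has $\Omega(n)\le2/\beta$, and so $\tau(n)\ll_\beta1$. Bounding the sums by Euler products and using Mertens' theorem gives
\begin{equation}\label{eq:roughsums}
\rsum_{n\le x^u}\frac1n\ll\frac u\beta\quad(u\ge\beta),\qquad\qquad\rsum_{d\le x}\frac{\tau(d)^A}d\ll_A\beta^{-2^A}.
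\end{equation}

The following is a special case of the fundamental lemma of sieve theory \cite[Theorem 6.9]{Opera}.

\begin{lem}[Fundamental lemma]\label{lem:FL}
Let $\cA$ be a finite multiset of integers and let $P$ be a product of distinct primes less than $z$. Let $g$ be multiplicative, with $0\le g(p)\le\min(k/p,1-1/p)$ for $p\mid P$. Suppose that $Y>0$ and
\[
\#\{a\in\cA:v\mid a\}=g(v)Y+r_v\qquad(v\mid P).
\]
If $D=z^u$ and $u$ is sufficiently large in terms of $k$, then
\[
\#\{a\in\cA:(a,P)=1\}=\big(1+O(e^{-u})\big)Y\prod_{p\mid P}(1-g(p))+O\Big(\sum_{v\mid P,\ v\le D}|r_v|\Big).
\]
\end{lem}

We always take $D=x^{\eta/2}$, so that $e^{-u}=\eps$ by \eqref{eq:params}.

\subsection{Prime number sums}
Our comparison sequence will be
\begin{equation}\label{eq:model}
w'_n:=\begin{cases}(\log x)/x&\text{if }x<n\le2x\text{ and }n\text{ is }\beta\text{-rough},\\0&\text{otherwise.}\end{cases}
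\end{equation}

\begin{lem}\label{lem:model}
Let $\beta$ be sufficiently small.
\begin{itemize}
\item[(a)] For every $\beta$-rough $d\le x^{1-\eta}$ we have $\sum_{d\mid n}w'_n=(1+O(\eps))V/d$.
\item[(b)] For fixed $h,r\ge1$ we have $(hr-1)!\sum_nw'_nU_r^{*h}(n)=1+O_{h,r}(\beta^r)$.
\end{itemize}
\end{lem}

\begin{proof}
For (a), apply Lemma \ref{lem:FL} to the integers in $(x/d,2x/d]$. We have $\prod_{p<z}(1-1/p)=(1+o(1))V/\log x$, and the remainder $O(x^{\eta/2})$ is negligible because $x/d\ge x^\eta$.

When $h=1$, part (b) follows from the prime number theorem. Let $h\ge2$. Proper prime powers contribute $o(1)$, so we may sum over $n=p_1\cdots p_h$ with all $p_i\ge z$. Put $m=p_1\cdots p_{h-1}$. If $m\le x/z$, the prime number theorem gives
\[
\frac{\log x}x\sum_{x/m<p_h\le2x/m}T(p_h)^r=(1+o(1))\frac{(1-T(m))^{r-1}}m.
\]
The terms with $x/z<m\le2x/z$ contribute $\ll_{\beta,h,r}\sum^*_{x/z<m\le2x/z}1/m=o(1)$. Summing over $p_1,\dots,p_{h-1}$ by Mertens' theorem, we find that
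\[
\sum_nw'_nU_r^{*h}(n)=\idotsint\limits_{\substack{t_1+\cdots+t_h=1\\ t_1,\dots,t_h\ge\beta}}\ \prod_{i=1}^h\frac{t_i^{r-1}}{(r-1)!}\,dt_1\cdots dt_{h-1}+o(1).
\]
Extending the range to $t_1,\dots,t_h\ge0$ changes the integral by $O_h(\beta^r)$. The extended integral is Dirichlet's, and equals $1/(hr-1)!$.
\end{proof}

\begin{lem}\label{lem:EHtau}
Assume \eqref{EH}. For fixed $\vartheta<1$ and $A,B\ge1$,
\[
\sum_{m\le y^\vartheta}\tau(m)^B\big(E(y;m)+1\big)\ll_{\vartheta,A,B}\frac y{(\log y)^A}.
\]
\end{lem}

\begin{proof}
The terms $1$ contribute $y^{\vartheta+o(1)}$. The trivial bound $E(y;m)\ll y/\phi(m)$ gives $\sum_{m\le y}\tau(m)^{2B}E(y;m)\ll_B y(\log y)^{O_B(1)}$. The lemma now follows from \eqref{EH} by the Cauchy--Schwarz inequality.
\end{proof}

\section{Sieving}\label{sec:sieve}

In this section we prove the form of Bombieri's asymptotic sieve that was described in Section \ref{sec:outline}. Recall the parameters \eqref{eq:params}.

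\begin{defn}[Regular sequences]\label{def:regular}
Let $A,C\ge1$ be fixed. A sequence $(w_n)$ is \emph{$(A,C)$-regular} if it is supported on $\beta$-rough integers $n=x^{1+o(1)}$, satisfies $0\le w_n\le x^{-1+o(1)}$, and
\begin{equation}\label{eq:regular}
\rsum_{d\le x^{1-\eta}}\tau(d)^A\,\Big|\sum_{d\mid n}w_n-\frac Vd\Big|\le C\beta^A.
\end{equation}
\end{defn}

A regular sequence satisfies
\begin{equation}\label{eq:mass}
\sum_nw_n\ll_{\beta,C}1,\qquad\qquad\sum_{\mu(n)=0}w_n\le x^{-\beta+o(1)}.
\end{equation}
The first bound is the term $d=1$ of \eqref{eq:regular}. The second holds because each $n$ that contributes is divisible by $p^2$ for some $p\ge z$. By Lemma \ref{lem:model} (a) and \eqref{eq:roughsums}, the sequence $(w'_n)$ is $(A,O_A(1))$-regular for every $A$.

\begin{thm}[Asymptotic sieve with a strong error term]\label{thm:sieve}
Fix integers $h,r\ge1$, and let $\beta$ be sufficiently small in terms of $h$ and $r$. If $(w_n)$ is $(2hr,C)$-regular, then
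\[
(hr-1)!\sum_nw_nU_r^{*h}(n)=1+(-1)^h\Big(1-\sum_pw_p\Big)+O_{h,r,C}(\beta^{r-1}).
\]
\end{thm}

We first compare $(w_n)$ with $(w'_n)$ on the functions produced by Lemma \ref{lem:identity}. The splitting of the convolution below goes back to Bombieri \cite{Bombieri} (see also \cite{FI78}). What matters here is the power of $\beta$ in the result.

\begin{lem}\label{lem:compare}
Fix integers $j_1,\dots,j_s\ge1$ with sum $J$, and let $F=M_{j_1}*\cdots*M_{j_s}$. Let $\beta$ be sufficiently small in terms of $J$. If $(w_n)$ is $(2J,C)$-regular, then
\[
\sum_n(w_n-w'_n)F(n)\ll_{J,C}\beta^{J-s-1}.
\]
\end{lem}

\begin{proof}
Implied constants in this proof may depend on $J$ and $C$. We take $\beta$ so small that $4\eta\le1/J$. Throughout, $n$ lies in the support of $(w_n)$ or $(w'_n)$, so $n$ is $\beta$-rough and $T(n)=1+o(1)$.

Fix a continuous function $\chi:\RR\to[0,1]$ which equals $1$ on $(-\infty,\eta]$ and $0$ on $[2\eta,\infty)$. For $\bt\in\RR^s$ and $1\le l\le s$, put
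\[
\Phi_0(\bt)=t_1^{j_1}\cdots t_s^{j_s}\prod_{i=1}^s\chi(t_i),\qquad
\Phi_l(\bt)=t_1^{j_1}\cdots t_s^{j_s}\,\big(1-\chi(t_l)\big)\prod_{i<l}\chi(t_i).
\]
These $s+1$ functions sum to $t_1^{j_1}\cdots t_s^{j_s}$. Hence $F=F_0+F_1+\cdots+F_s$, where
\begin{equation}\label{eq:Fl}
F_l(n):=\sum_{n=m_1\cdots m_sf_1\cdots f_s}\mu(m_1)\cdots\mu(m_s)\,\Phi_l\big(T(f_1),\dots,T(f_s)\big).
\end{equation}

\medskip
\textbf{The terms with $l\ge1$.}
In \eqref{eq:Fl} let $d=n/f_l$ be the product of the other $2s-1$ variables. Then $T(f_l)=1-T(d)+o(1)$. The sum has $O_\beta(1)$ terms, and the fixed function $\Phi_l$ is uniformly continuous on $[-1,2]^s$. So we may replace $T(f_l)$ by $1-T(d)$ with a total error $o(1)$, uniformly in $n$. This gives
\[
F_l(n)=\sum_{d\mid n}\xi_d+o(1),
\]
where
\[
\xi_d=\sum_{d=m_1\cdots m_s\prod_{i\ne l}f_i}\mu(m_1)\cdots\mu(m_s)\,\Phi_l\big(T(f_1),\dots,1-T(d),\dots,T(f_s)\big)
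\]
and $1-T(d)$ occupies the $l$th place. The coefficient $\xi_d$ does not depend on $n$. The factor $1-\chi(1-T(d))$ makes it vanish unless $d\le x^{1-\eta}$. In that range all arguments of $\Phi_l$ lie in $[0,1]$, so $|\xi_d|\le\tau(d)^{2s}\le\tau(d)^{2J}$. Applying \eqref{eq:regular} and \eqref{eq:mass} to both sequences, we obtain
\begin{equation}\label{eq:typeIpart}
\sum_n(w_n-w'_n)F_l(n)=\rsum_{d\le x^{1-\eta}}\xi_d\sum_{d\mid n}(w_n-w'_n)+o(1)\ll\beta^{2J}.
\end{equation}

\medskip
\textbf{The term $l=0$.}
A nonzero summand in \eqref{eq:Fl} now has $f_i\le x^{2\eta}$ for all $i$, and has modulus at most $(2\eta)^J$. The largest $m_i$ is then at least $x^{1/s-2\eta-o(1)}$. Since $1/s\ge4\eta$, it satisfies $n/m_i\le x^{1-\eta}$. Therefore
\[
|F_0(n)|\le s(2\eta)^J\sum_{d\mid n,\ d\le x^{1-\eta}}\kappa(d),
\]
where $\kappa(d)$ is the number of factorizations $d=m_2\cdots m_sf_1\cdots f_s$ with all $f_i\le x^{2\eta}$. We have $\kappa(d)\le\tau(d)^{2J}$, and \eqref{eq:roughsums} gives
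\[
\rsum_{d\le x}\frac{\kappa(d)}d\ll\beta^{-(s-1)}\Big(\frac\eta\beta\Big)^s.
\]
Since $w_n\ge0$ and $w'_n\ge0$, it follows from \eqref{eq:regular} that
\[
\sum_n(w_n+w'_n)|F_0(n)|\ll\eta^J\beta^{-s}\Big(\frac\eta\beta\Big)^s=\beta^{J-s}\Big(\log\frac1\beta\Big)^{2J+2s}\ll\beta^{J-s-1}.
\]
Together with \eqref{eq:typeIpart}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sieve}]
Let $W=(hr-1)!\,\big(U_r^{*h}+(-1)^hU_{hr}\big)$. By Lemma \ref{lem:identity}, $W$ is a linear combination of functions to which Lemma \ref{lem:compare} applies with $J=hr$ and $J-s\ge r$. Hence
\[
\sum_nw_nW(n)=\sum_nw'_nW(n)+O_{h,r,C}(\beta^{r-1})=1+(-1)^h+O_{h,r,C}(\beta^{r-1}).
\]
In the last step we used Lemma \ref{lem:model} (b) for the pairs $(h,r)$ and $(1,hr)$. Finally, $(hr-1)!\,U_{hr}(p)=1+o(1)$ for the primes $p$ in the support of $(w_n)$. So \eqref{eq:mass} gives
\[
(hr-1)!\sum_nw_nU_{hr}(n)=\sum_pw_p+o(1),
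\]
and the theorem follows.
\end{proof}

\section{Distribution of the systems}\label{sec:distribution}

The next proposition is the only step of the proof that uses \eqref{EH}. The conjecture is applied only to primes, namely the primes $L_i(n)/q_i$ for one value of $q_i$ at a time.

\begin{prop}\label{prop:wd}
Assume \eqref{EH}. For every fixed $S\subseteq[k]$ and every $\delta$ satisfying \eqref{eq:delta}, the system $\sY(S,\delta)$ is well-distributed.
\end{prop}

\begin{proof}
Fix $i\ne j$, $A\ge1$ and a sufficiently small $\beta$. Throughout, $d\le x^{1-\eta}$ is $\beta$-rough and $\bq\in\cQ_1\times\cdots\times\cQ_k$. Put
\[
Q=q_1\cdots q_k,\qquad P=\prod_{p<z,\ p\nmid Q}p.
\]
For large $x$ we have $Q<z$ and $y_i>z$. In particular $d,P,q_1,\dots,q_k$ are pairwise coprime. Let $Z(\bq,d)$ be the number of $n\in(x,2x]$ such that
\begin{equation}\label{eq:conditions}
q_l\mid L_l(n)\ \ (l\in[k]),\qquad d\mid L_j(n),\qquad L_i(n)/q_i\text{ is prime},
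\end{equation}
and $\prod_{l\ne i}L_l(n)$ is coprime to $P$.

\medskip
\textbf{Negligible terms.}
Since $\tau(d)^A\ll_{\beta,A}1$, any errors which total $o(1)$ over all $d$ may be ignored in \eqref{eq:WD}.

Every pair $(n,\bq)$ counted by $XN_\beta(y_i\text{ prime},\ d\mid y_j)$ is counted by $\sum_\bq Z(\bq,d)$. A prime $q_l$ does not divide $\Delta$, so it divides only one of the forms. Hence the converse can fail only when $q_l^2\mid L_l(n)$ for some $l\in S$. The number of such pairs is
\[
\ll\sum_\bq\Big(\frac x{Qx^\delta}+1\Big)\ll x^{1-\delta}=o(X),
\]
by \eqref{eq:sing} and \eqref{eq:delta}. Each pair affects $O_\beta(1)$ values of $d$. We may therefore replace $N_\beta(y_i\text{ prime},\ d\mid y_j)$ by $X^{-1}\sum_\bq Z(\bq,d)$ in \eqref{eq:WD}.

Next, $\Delta$ has $O_\beta(1)$ prime factors $p\ge z$, and each divides $L_j(n)$ for $O(x/z)$ values of $n$. So the $d$ with $(d,\Delta)>1$ contribute at most $x^{1-\beta+o(1)}$ to $\sum_d\sum_\bq Z(\bq,d)$, and $O_\beta(1/z)$ to $\sum_d1/d$. From now on we assume that $(d,\Delta)=1$.

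\medskip
\textbf{Application of the fundamental lemma.}
Let $\rho_i(p)$ be the number of roots of $L_i$ modulo $p$. It is $0$ if $p\mid a_i$, and $1$ otherwise. Let $\cA$ be the multiset of values $\prod_{l\ne i}L_l(n)$, for $n\in(x,2x]$ satisfying \eqref{eq:conditions}. We count the multiples in $\cA$ of a divisor $v$ of $P$.

Put $M=dvQ/q_i$. Since \eqref{eq:conditions} implies $(L_i(n),v)=1$, we are counting $n$ with
\[
q_l\mid L_l(n)\ \ (l\ne i),\qquad d\mid L_j(n),\qquad v\mid\prod_{l\ne i}L_l(n),\qquad(L_i(n),v)=1,
\]
for which $L_i(n)/q_i$ is a prime. The displayed conditions define $\prod_{p\mid v}(\rho(p)-\rho_i(p))$ classes $n_0$ modulo $M$. Each has $(L_i(n_0),a_iM)=1$, because $(a_i,b_i)=1$ and $(dQ,\Delta)=1$. Also $(q_i,a_iM)=1$. Thus $n\mapsto L_i(n)/q_i$ is a bijection from the integers $n\equiv n_0\pmod M$ with $q_i\mid L_i(n)$ onto a reduced residue class modulo $|a_i|M$.

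Let $Y_1=L_i(x)/q_i$ and $Y_2=L_i(2x)/q_i$. Both are $\asymp x/q_i$, and the prime number theorem gives
\[
\Pi:=|\pi(Y_2)-\pi(Y_1)|=(1+o(1))\frac{|a_i|\,x}{q_i\log x}.
\]
Each class $n_0$ contributes
\[
\frac{\Pi}{\phi(|a_i|M)}+O\big(E(Y_1;|a_i|M)+E(Y_2;|a_i|M)+1\big)
\]
to the count, and $\phi(|a_i|M)=\phi(|a_i|)\phi(dQ/q_i)\prod_{p\mid v}(p-\rho_i(p))$. We are therefore in the setting of Lemma \ref{lem:FL}, with
\[
Y=\frac\Pi{\phi(|a_i|)\phi(dQ/q_i)},\qquad g(p)=\frac{\rho(p)-\rho_i(p)}{p-\rho_i(p)}\le\frac{\rho(p)}p,
\]
and with
\[
r_v\ll\tau(v)^k\big(E(Y_1;|a_i|M)+E(Y_2;|a_i|M)+1\big).
\]
Taking $D=x^{\eta/2}$, we obtain
\begin{equation}\label{eq:Z}
Z(\bq,d)=(1+O(\eps))\,Y\prod_{p\mid P}\frac{1-\rho(p)/p}{1-\rho_i(p)/p}+O\big(R(\bq,d)\big),
\end{equation}
where $R(\bq,d)=\sum_{v\mid P,\ v\le D}|r_v|$.

\medskip
\textbf{The remainder.}
Fix $q_i$, and hence $Y_1$ and $Y_2$. Every modulus $m=|a_i|M$ that occurs satisfies
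\[
m\le x^{1-\eta/2+o(1)}\le\min(Y_1,Y_2)^{1-\eta/3}.
\]
It arises from at most $\tau(m)^{k+1}$ choices of $d$, $v$ and $(q_l)_{l\ne i}$. By Lemma \ref{lem:EHtau} with $B=2k+1$,
\begin{equation}\label{eq:R}
\sum_\bq\sum_dR(\bq,d)\ll_\beta\sum_{q_i\in\cQ_i}\frac x{q_i(\log x)^{k+1}}=o(X).
\end{equation}

\medskip
\textbf{The main term.}
The integer $dQ$ has $O_\beta(1)$ prime factors, all larger than $x^\delta$. At the cost of a factor $1+o(1)$, we may therefore replace $\phi(dQ/q_i)$ by $dQ/q_i$ and extend the product in \eqref{eq:Z} to all $p<z$. We have
\[
\frac{|a_i|}{\phi(|a_i|)}\prod_{p<z}\Big(1-\frac{\rho_i(p)}p\Big)^{-1}=\prod_{p<z}\Big(1-\frac1p\Big)^{-1}.
\]
Also $\rho(p)=k$ for all but $O_\beta(1)$ primes $p\ge z$, so the primes $p\ge z$ contribute a factor $1+o(1)$ to $\fS$. Hence, uniformly in $\bq$ and $d$,
\begin{align*}
Y\prod_{p\mid P}\frac{1-\rho(p)/p}{1-\rho_i(p)/p}&=(1+o(1))\frac{\fS x}{dQ\log x}\prod_{p<z}\Big(1-\frac1p\Big)^{k-1}\\
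&=(1+o(1))\frac{\fS x}{Q(\log x)^k}\cdot\frac{V^{k-1}}d.
\end{align*}
Since $\sum_\bq1/Q=H$, summing \eqref{eq:Z} over $\bq$ gives
\[
\frac1X\sum_\bq Z(\bq,d)=(1+O(\eps))\frac{V^{k-1}}d+O\Big(\frac1X\sum_\bq R(\bq,d)\Big).
\]
By \eqref{eq:roughsums} and \eqref{eq:R}, the left side of \eqref{eq:WD} is $\ll_A\eps V^{k-1}\beta^{-2^A}+o(1)\ll_A\beta^A$.
\end{proof}

\section{Parity around an odd cycle}\label{sec:parity}

In this section we prove Proposition \ref{prop:cycle}, and with it Theorems \ref{thm:six} and \ref{thm:graph}.

\subsection{Extreme pairs determine parity}
The following proposition is the precise form of \eqref{eq:extremes}.

\begin{prop}\label{prop:parity}
Consider a well-distributed system, and let $i\ne j$.
\begin{itemize}
\item[(a)] If $\{i,j\}$ is empty, then $N_\alpha(y_i\text{ prime},\ \lambda(y_j)=-1)=o(1)$ for every fixed $\alpha>0$.
\item[(b)] If $\{i,j\}$ is saturated, then $N_\alpha(y_i\text{ prime},\ \lambda(y_j)=+1)=o(1)$ for every fixed $\alpha>0$.
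\item[(c)] If $N_\beta(y_i\text{ prime},\ \Omega(y_j)=2)=o(1)$ for every fixed $\beta>0$, then $\{i,j\}$ is saturated.
\end{itemize}
\end{prop}

\begin{proof}
For small $\beta$, put
\[
w_n=V^{2-k}N_\beta(y_i\text{ prime},\ y_j=n).
\]
By Definitions \ref{def:system} and \ref{def:wd}, and since $V\ge1$, this sequence is $(A,O_A(1))$-regular for any fixed $A$. Also
\begin{equation}\label{eq:wp}
\sum_pw_p=V^{2-k}N_\beta(y_i,y_j\text{ prime}).
\end{equation}

We prove (a) and (b) together. Fix $h\ge1$, which is to be odd in case (a) and even in case (b). In either case, \eqref{eq:wp} and Definition \ref{def:pairs} give
\[
1+(-1)^h\Big(1-\sum_pw_p\Big)\ll\beta^{k-1}.
\]
Theorem \ref{thm:sieve} with $r=k$ now shows that $\sum_nw_nU_k^{*h}(n)\ll_h\beta^{k-1}$.

The function $U_k^{*h}$ is non-negative. If $n$ is $\alpha$-rough and $\Omega(n)=h$, then $U_k^{*h}(n)\ge(\alpha^k/(k-1)!)^h$. For $\beta\le\alpha$, every $\alpha$-rough integer is $\beta$-rough. Hence
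\[
N_\alpha(y_i\text{ prime},\ \Omega(y_j)=h)\ll_{\alpha,h}V^{k-2}\sum_nw_nU_k^{*h}(n)\ll_{\alpha,h}\beta.
\]
The left side does not involve $\beta$. Letting $x\to\infty$ and then $\beta\to0$, we see that it is $o(1)$. An $\alpha$-rough coordinate has $1\le\Omega(y_j)\le2/\alpha$, so summing over $h$ proves (a) and (b).

For (c), fix $r\ge1$. The function $U_r^{*2}$ is $O_{\beta,r}(1)$ on the support of $(w_n)$, and it vanishes on squarefree $n$ unless $\Omega(n)=2$. By the hypothesis and \eqref{eq:mass}, we have $\sum_nw_nU_r^{*2}(n)=o(1)$. Theorem \ref{thm:sieve} with $h=2$ then gives $\sum_pw_p=2+O_r(\beta^{r-1})$. Since $r$ is arbitrary, \eqref{eq:wp} shows that $\{i,j\}$ is saturated.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cycle}}
By an \emph{edge} we mean one of the pairs $\{1,2\},\dots,\{t-1,t\},\{t,1\}$. Suppose that every edge is empty in $\sY_0$. We write $N^0_\alpha$ for the counting function of $\sY_0$.

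\medskip
\textbf{Step 1. The choice of $\delta$.}
Let
\[
B(\alpha;x):=\sum_{(i,j)}N^0_\alpha(y_i\text{ prime},\ \lambda(y_j)=-1),
\]
where the sum is over both orientations of every edge. By Propositions \ref{prop:wd} and \ref{prop:parity} (a), we have $B(\alpha;x)=o(1)$ for each fixed $\alpha>0$. We can therefore choose $x_1<x_2<\cdots$ such that $x_\nu\ge\exp(\nu^2)$ and $B(1/\nu;x)\le1/\nu$ whenever $x\ge x_\nu$. Set $\delta=1/\nu$ for $x_\nu\le x<x_{\nu+1}$. Then \eqref{eq:delta} holds, and
\begin{equation}\label{eq:B}
B(\delta;x)=o(1).
\end{equation}

\medskip
\textbf{Step 2. Reversing the parity at alternate vertices.}
Let $S=\{3,5,\dots,t\}$. From now on we work in $\sY(S,\delta)$, which is well-distributed by Proposition \ref{prop:wd}. Since $t$ is odd, the edge $\{1,2\}$ has no end in $S$, and every other edge has exactly one.

Fix $\beta>0$, and take $x$ so large that $(k+1)\delta<\beta$. Suppose that $(n,\bq)$ gives a vector $\by$ with $\beta$-rough coordinates. Then every $L_l(n)=q_ly_l$ is $\delta$-rough. Moreover $\bq$ is determined by $n$, since $q_l=P^-(L_l(n))$ for $l\in S$.

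Now let $\{i,j\}$ be an edge with $i\notin S$, so that $y_i=L_i(n)$. The condition $\lambda(L_j(n))=-1$ means $\lambda(y_j)=-1$ if $j\notin S$, and $\lambda(y_j)=+1$ if $j\in S$. Comparing the two systems and using \eqref{eq:B}, we obtain
\begin{align*}
N_\beta(y_1\text{ prime},\ \lambda(y_2)=-1)&\le H^{-1}B(\delta;x)=o(1),\\
N_\beta(y_i\text{ prime},\ \lambda(y_j)=+1)&\le H^{-1}B(\delta;x)=o(1)\qquad(j\in S).
\end{align*}
The first line shows that $\{1,2\}$ is empty in $\sY(S,\delta)$. The second line and Proposition \ref{prop:parity} (c) show that every other edge is saturated in $\sY(S,\delta)$.

\medskip
\textbf{Step 3. Going around the cycle.}
We claim that $\{1,j\}$ is empty in $\sY(S,\delta)$ for $2\le j\le t$. For $j=2$ this was shown in Step 2. Suppose that it holds for some $j$ with $2\le j<t$. Splitting according to the value of $\lambda(y_j)$ gives, for any fixed $\alpha>0$,
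\begin{multline*}
N_\alpha(y_1,y_{j+1}\text{ prime})\le N_\alpha(y_1\text{ prime},\ \lambda(y_j)=-1)\\
+N_\alpha(y_{j+1}\text{ prime},\ \lambda(y_j)=+1).
\end{multline*}
The first term on the right is $o(1)$ by Proposition \ref{prop:parity} (a), because $\{1,j\}$ is empty. The second is $o(1)$ by Proposition \ref{prop:parity} (b), because $\{j,j+1\}$ is saturated. So $\{1,j+1\}$ is empty, and the claim follows by induction.

In particular, $\{1,t\}$ is empty. But it is an edge other than $\{1,2\}$, so it is saturated by Step 2. This contradiction proves Proposition \ref{prop:cycle}.\qed

\section{The two disjunctions}\label{sec:corollaries}

\begin{proof}[Proof of Corollary \ref{cor:goldbach}]
Suppose that there are only finitely many twin primes. Let $N'$ be large, with $N'\equiv0$ or $4\pmod6$. The forms
\[
n,\qquad n+2,\qquad N'-n
\]
have $\Delta\ne0$, $\rho(2)=1$ and $\rho(3)=2$, so they are admissible. They satisfy \eqref{eq:size} with $x=N'/4$ and $K=3$. By Theorem \ref{thm:graph} for a triangle, two of them are prime for some $n\in(x,2x]$. For large $N'$ these cannot be the first two. So $N'$ or $N'+2$ is a sum of two primes. Taking $N'=N-2$ and $N'=N$ gives (b).
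\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pentagon}]
Suppose that (a) fails for some positive multiple $h$ of $6$. Either let $L(n)=2n+1$ with $x$ large, or let $L(n)=N-2n$ with $N$ large and odd and $x=N/6$. Consider the five forms
\[
n,\qquad n+h,\qquad L(n+h),\qquad L(n+h/2),\qquad L(n),
\]
and let $G$ be the cycle which joins them in this order. They satisfy \eqref{eq:size} with $K=5$.

We check that they are admissible. The roots of the first two forms are distinct integers, and those of the last three are distinct halves of odd integers, so $\Delta\ne0$. Since $6\mid h$, we have $\rho(2)=1$ and $\rho(3)\le2$. If $5\mid h$ then $\rho(5)\le2$. If $5\nmid h$, the first two forms have no roots in the set $\{h,2h,3h\}$ modulo $5$. The roots of the last three form a progression with common difference $h/2\equiv3h\pmod5$. A progression modulo $5$ whose terms are $h,2h,3h$ must have their mean $2h$ as its middle term, so its common difference is $\pm h$. Hence $\rho(5)\le4$. For $p>5$ we have $\rho(p)\le5<p$.

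By Theorem \ref{thm:graph}, some edge of $G$ is a pair of primes for some $n\in(x,2x]$. Three of the edges join forms which differ by $h$, and these are excluded when $x$ is large. Each of the other two gives a prime $p>x$ with $L(p)$ prime. The two choices of $L$ give the two assertions of (b).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bombieri} Enrico Bombieri, \emph{The asymptotic sieve}, Rend. Accad. Naz. XL (5) {\bf 1/2} (1975/76), 243--269.

\bibitem{Debouzy} Nathalie Debouzy, \emph{Twins almost prime under a Elliott--Halberstam's conjecture}, preprint (2019), arXiv:1907.06393.

\bibitem{EH} P. D. T. A. Elliott and H. Halberstam, \emph{A conjecture in prime number theory}, Symposia Mathematica, Vol. IV (INDAM, Rome, 1968/69), Academic Press, London, 1970, 59--72.

\bibitem{Ford} Kevin Ford, \emph{On Bombieri's asymptotic sieve}, Transactions of the American Mathematical Society {\bf 357} (2005), 1663--1674.

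\bibitem{FI78} John Friedlander and Henryk Iwaniec, \emph{On Bombieri's asymptotic sieve}, Annali della Scuola Normale Superiore di Pisa, Classe di Scienze (4) {\bf 5} (1978), 719--756.

\bibitem{Opera} John Friedlander and Henryk Iwaniec, \emph{Opera de Cribro}, Colloquium Publications {\bf 57}, American Mathematical Society, 2010.

\bibitem{GPY} Daniel A. Goldston, J\'anos Pintz and Cem Y. Y\i ld\i r\i m, \emph{Primes in tuples I}, Annals of Mathematics (2) {\bf 170} (2009), 819--862.

\bibitem{Lau} Cheuk Fung (Joshua) Lau, \emph{Limit points of normalised prime gaps under the Elliott--Halberstam conjecture}, preprint, arXiv:2612.45187.

\bibitem{Lewulis} Pawe\l{} Lewulis, \emph{Clusters of primes revisited}, preprint (2026), arXiv:2610.41113.

\bibitem{Maynard} James Maynard, \emph{Small gaps between primes}, Annals of Mathematics (2) {\bf 181} (2015), 383--413.

\bibitem{Polymath} D. H. J. Polymath, \emph{Variants of the Selberg sieve, and bounded intervals containing many primes}, Research in the Mathematical Sciences {\bf 1} (2014), article 12; arXiv:1407.4897.

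\bibitem{Stadlmann} Julia Stadlmann, \emph{Bounded gaps between primes}, preprint (2026), arXiv:2608.31126.

\bibitem{Tao} Terence Tao, \emph{A general parity problem obstruction}, blog post, What's new, November 2014.

\bibitem{Zhang} Yitang Zhang, \emph{Bounded gaps between primes}, Annals of Mathematics (2) {\bf 179} (2014), 1121--1174.

\end{thebibliography}
\end{document}
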